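\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\FF{{\mathcal F}}
\def\PP{{\mathcal P}}
\def\B{{\mathcal B}}
\def\fa{{\mathfrak a}}
\def\irr{{\rm irr}}
\def\rd{{\rm rd}}
\def\Ma{{\rm M}}
\def\Prob{{\rm Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{On van der Waerden's conjecture, uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that van der Waerden's conjecture holds with an absolute constant: among monic integer polynomials of degree $n\geq3$ and height at most $H$, the proportion whose Galois group is not $S_n$ is $O(1/H)$, uniformly in $n$.

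Once $H$ exceeds an absolute constant, this proportion is $(1+O(n^{-1/2}))/(2H+1)$. If $n$ is large and $H$ exceeds a fixed power of $n$, the irreducible polynomials contribute at most $H^{-n/20000}$ to it.
\end{abstract}

\section{Introduction}

One of the oldest problems of arithmetic statistics asks how often an integer polynomial fails to have the full symmetric group as its Galois group. For integers $n\geq 3$ and $H\geq 1$, let $\FF$ be the set of polynomials $x^n+a_{n-1}x^{n-1}+\cdots+a_0$ with $a_i\in\Z\cap[-H,H]$. Let $P_n(H)$ be the proportion of $f\in\FF$ whose Galois group is not $S_n$, and let $P_n^\irr(H)$ be the proportion that are in addition irreducible. The polynomials with $a_0=0$ show that $P_n(H)\geq 1/(2H+1)$, and van der Waerden \cite{vdW} conjectured that this is the true order of magnitude. Chow--Dietmann \cite{CD} treated cubics and quartics, and Bhargava \cite{Bh} proved that $P_n(H)=O_n(1/H)$ for every $n\geq3$. Anderson et al.\ \cite{A8} then obtained $P_n^\irr(H)=O_n(H^{-1-1/440})$ for $n\geq40$. Very recently, Ben-Porath \cite{BP} used the uniform Bombieri--Lang theorem to prove $P_n^\irr(H)=O_n(H^{1-\lfloor n/2\rfloor})$ for $n\geq6$. In all of these bounds the degree is fixed and the constant depends on it.

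A second line of work lets the degree grow. In various such models, Bary-Soroker--Kozma \cite{BK}, Breuillard--Varj\'u \cite{BV} (assuming the Riemann hypothesis for Dedekind zeta functions) and Bary-Soroker--Koukoulopoulos--Kozma \cite{BKK} showed that the Galois group usually contains $A_n$; see also the recent work of Blachar--Breuillard--Kozma \cite{BBK}. Bary-Soroker--Goldgraber \cite{BG} joined the two regimes by proving that $P_n(H)\to0$ as $H\to\infty$, however $n$ varies. As for the rate, Gallagher's large sieve bound \cite{Gal} remains useful when $H$ exceeds a power of $n$, but it saves at most $H^{1/2}$.

Here we establish van der Waerden's rate for all degrees and heights at once.

\begin{theorem}\label{thm:main}
We have $P_n(H)=O(1/H)$ for all $n\geq3$ and $H\geq1$. More precisely, there is an absolute constant $H_0$ such that for all $n\geq3$ and $H\geq H_0$,
$$P_n(H)=\frac{1+O(n^{-1/2})}{2H+1}.$$
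The implied constants are absolute.
\end{theorem}

The irreducible polynomials make a far smaller contribution.

\begin{theorem}\label{thm:irr}
There are absolute constants $C_1,C_2\geq1$ such that
\begin{eqnarray*}
P_n^\irr(H)&\leq& H^{-n/20000}\qquad\qquad\mbox{if } n\geq C_1 \mbox{ and } H\geq n^{C_1},\\
P_n^\irr(H)&\leq& \exp(-n^{1/5000})\qquad\mbox{if } C_2\leq H\leq n^{C_1}.
\end{eqnarray*}
\end{theorem}

The first exponent has the right order in $n$, since $x^n-2$ alone contributes $(2H+1)^{-n}$. We have not optimized the constant $1/20000$. For fixed $n$ the exponent in \cite{BP} is much better; what is new in Theorem \ref{thm:irr} is the uniformity.

As in \cite{Bh}, we detect small Galois groups through ramification. Let $\FF^\irr$ be the set of irreducible $f\in\FF$. For such $f$, put $K_f=\Q[x]/(f)$, let $D_f$ be the absolute discriminant of $K_f$, and let $D_f^\square$ be the largest squarefull divisor of $D_f$. Write $\rd(F)$ for the root discriminant of a number field $F$. If the Galois group of $f$ is not $S_n$, then
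\begin{equation}\label{eq:reduction}
\rd(F)^n\leq D_f^\square\quad\mbox{for some field $F$ with $\Q\neq F\subseteq K_f$.}
\end{equation}
Indeed, if the group is imprimitive, take any proper intermediate field $F$; then ${\rm Disc}(F)^{[K_f:F]}$ divides $D_f$. If the group is primitive, it contains no transposition by Jordan's theorem. No prime then divides $D_f$ exactly once, and we take $F=K_f$. Theorem \ref{thm:irr} is thus a consequence of the following estimates.

\begin{theorem}\label{thm:tail}
If $C_1$ is a sufficiently large absolute constant, $n\geq C_1$ and $H\geq n^{C_1}$, then:
\begin{itemize}
\item[{\rm (a)}] at most $H^{(1-1/18000)n}$ polynomials $f\in\FF^\irr$ have $D_f^\square>H^{n/1600}$;
\item[{\rm (b)}] for at most $H^{9n/10}$ polynomials $f\in\FF^\irr$ does $K_f$ contain a field $F\neq\Q$ with $\rd(F)\leq H^{1/1600}$.
\end{itemize}
If $C_2$ is sufficiently large in terms of $C_1$ and $C_2\leq H\leq n^{C_1}$, then:
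\begin{itemize}
\item[{\rm (c)}] at most $\exp(-n^{1/5000})\,\#\FF$ polynomials $f\in\FF^\irr$ have $D_f^\square>\exp(n^{2/3})$.
\end{itemize}
\end{theorem}

Here is an outline of the argument. If $p$ is odd and $p^2\mid D_f$, then $f$ has a triple root or two multiple roots modulo $p$. The main difficulty comes from large $p$. The usual tool is the sieve of Ekedahl \cite{Ek}, which eliminates one coefficient and saves at most one power of $H$. We use instead the fact that these conditions are linear in $f$ once the roots are fixed. We construct an auxiliary polynomial that vanishes on the jets of a large random sample of polynomials, and show that it must then vanish far too often. This step is an arithmetic version of the degree reduction argument of Guth--Katz \cite{GK}.

Smaller primes are handled by counting the elements of $\FF$ in ideals of $\Z[x]$. For part (b), we adapt Couveignes's small models of number fields \cite{Cou}, taking a root of $f$ as one of two coordinates. For reducible polynomials we follow Dubickas--Konyagin \cite{DK} when $H$ is large. When $H$ is small we follow Konyagin \cite{Kon2} and \cite{BK,BKK}, after a decoupling step that makes the reductions modulo different primes exactly independent.

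Section \ref{sec:prelim} expresses ramification in terms of ideals of $\Z[x]$ and records some elementary lemmas. Section \ref{sec:sieve} contains the sieve for large primes. Sections \ref{sec:large} and \ref{sec:small} prove Theorem \ref{thm:tail} and count reducible polynomials, for large and small heights respectively. Theorems \ref{thm:main} and \ref{thm:irr} are deduced in Section \ref{sec:proof}.

\section{Passing to ideals of $\Z[x]$}\label{sec:prelim}

Let $\PP_m(T)$ be the set of integer polynomials of degree less than $m$ with coefficients in $[-T,T]$. We write $N\fa$ for the index of an ideal $\fa\subseteq\Z[x]$, and $\Ma(g)$ for the Mahler measure of $g$. Every $f\in\FF$ satisfies $\Ma(f)\leq\|f\|_2\leq2\sqrt nH$. Implied constants are absolute unless we say otherwise.

\subsection{Ramified primes}

Given $f$ and a prime $p$, let $w_p\in\F_p[x]$ be the monic squarefull divisor of $f\bmod p$ of largest degree.

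\begin{lemma}\label{lem:local}
Let $f\in\FF^\irr$ and suppose $p^2\mid D_f$. There are $J\geq0$ with $p^J\leq n$ and monic $F_1,\ldots,F_J\in\Z[x]$ such that
$$1\leq\deg F_j\leq\deg w_p,\qquad f\in(p^j,F_j),\qquad F_j'\equiv0\pmod{p^j},$$
and $v_p(D_f)<\deg w_p+\sum_j\deg F_j$. If $p$ is odd, then $\deg w_p\geq3$.
\end{lemma}

\begin{proof}
Factor $f=\prod f_i$ into monic irreducibles over $\Z_p$. Let $K_i=\Q_p(\theta_i)$ be the corresponding fields, with ramification indices $e_i$. Let $\delta_i$ be the valuation of the different of $K_i$, normalized by $v_p(p)=1$, so that $v_p(D_f)=\sum\delta_i\deg f_i$. We have $\delta_i<1+v_p(e_i)$ by \cite[III, \S6]{Se}. Put $j_i=\lfloor\delta_i\rfloor$ and $J=\max j_i$. Then $p^{j_i}\mid e_i$, and so $p^J\leq n$.

If $K_i$ is ramified, then $f_i\bmod p$ is a proper power of an irreducible polynomial. Hence the ramified $f_i$ have total degree at most $\deg w_p$. Take $F_j\equiv\prod_{j_i\geq j}f_i\pmod{p^j}$. The bound on $v_p(D_f)$ follows from $\delta_i<1+j_i$.

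If $j_i\geq j$, then all integers of $K_i$ have trace divisible by $p^j$. Since $f_i'/f_i=\sum_{h\geq0}{\rm Tr}(\theta_i^h)x^{-h-1}$, we get $f_i'\equiv0\pmod{p^j}$, and hence $F_j'\equiv0\pmod{p^j}$.

Finally, if $J=0$ then $\deg w_p>v_p(D_f)\geq2$, and if $J\geq1$ then $\deg w_p\geq p$.
\end{proof}

\subsection{Three elementary lemmas}

\begin{lemma}\label{lem:fibre}
Let $\varphi$ be an additive homomorphism on $\Z[x]$. If $\varphi$ takes $I$ values on $\PP_m(H)$ and some fibre contains a proportion $\mu$ of $\PP_m(H)$, then $\mu I\leq2^m$.
\end{lemma}

\begin{proof}
Adding the elements of this fibre to representatives of the $I$ values produces distinct elements of $\PP_m(2H)$.
\end{proof}

\begin{lemma}\label{lem:span}
Let $u_1,\ldots,u_r\in\Q[x]$ be nonzero of degree less than $m$, with greatest common divisor $g$, and let $j\geq2m$. The multiples of $g$ of degree less than $j$ are spanned by those $x^hu_i$ that have degree less than $j$.
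\end{lemma}

\begin{proof}
Write such a multiple as $\sum b_iu_i$ with $b_2,\ldots,b_r$ reduced modulo $u_1$. The terms with $i\geq2$ have degree less than $j$, and hence so does the first.
\end{proof}

For a nonzero integer polynomial $g$ in one or two variables, define its \emph{size} by $s(g)=\deg g+\log\Ma(g)$. Then $s(g)\geq0$ and $s(gh)=s(g)+s(h)$, and Mahler's inequalities give $\Ma(g)\leq\|g\|_1\leq e^{2s(g)}$. Divisibility below refers to the polynomial ring over $\Z$, so that prime numbers count as irreducible. Every irreducible $A$ has $s(A)\geq\log2$.

\begin{lemma}\label{lem:bezout}
\begin{itemize}
\item[{\rm (a)}] Let $A,g\in\Z[z]$, with $A$ irreducible and $A\nmid g$. The maximal ideals $\mathfrak m$ containing $A$ and $g$ satisfy $\sum\log N\mathfrak m\ll s(A)s(g)$.
\item[{\rm (b)}] A family of nonzero elements of $\Z[z]$ of size at most $S$, with no common factor, lies in $O(S^2)$ maximal ideals.
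\item[{\rm (c)}] For such a family in $\Z[z_1,z_2]$, there is a nonzero $G\in\Z[z_1]$ of size $O(S^2)$ that vanishes at every common zero of the family over every field.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear if $A$ is constant. Otherwise the resultant of $A$ and $g$ is nonzero, and its logarithm is $O(s(A)s(g))$. It is divisible by $\prod N\mathfrak m$, because the corank of the Sylvester matrix modulo $p$ is at least the degree of the greatest common divisor modulo $p$.

For (b) and (c), let $A$ run over the irreducible factors of one member of the family, and choose a member $g_A$ not divisible by $A$. Summing (a) over $A$ gives (b). For (c), put $G_A=A$ if $A\in\Z[z_1]$, and $G_A={\rm Res}_{z_2}(A,g_A)$ otherwise. Then $G_A$ is a nonzero element of $(A,g_A)$ of size $O(s(A)S)$, and we take $G=\prod G_A$.
\end{proof}

\section{Sieving at large primes using the polynomial method}\label{sec:sieve}

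Let $m,\lambda$ be positive integers with $\lambda(m-1)<n$, and put $\PP=\PP_m(H)$ and $X=H^m$. Fixing all coefficients except those of $1,x^\lambda,\ldots,x^{\lambda(m-1)}$ partitions $\FF$ into \emph{slices}
$$\FF_0=\{f_0+u(x^\lambda)\colon u\in\PP\}.$$
Fix $0<\tau\leq1$. In this section, $o(1)$ denotes a quantity that tends to $0$ with $\log(2^mnH)/\log X$, at a rate depending only on $\tau$, and we assume that this ratio is small.

We say that $r\in\overline{\F}_p$ is \emph{$\tau$-spread} if $p\nmid\lambda$ and $u(r^\lambda)$ takes at least $X^\tau$ values as $u$ runs over $\PP$. Such an $r$ is nonzero, because $2H+1<X^\tau$.

\begin{theorem}\label{thm:sieve}
Let $\FF_0$ be a slice.
\begin{itemize}
\item[{\rm (a)}] Let $G\in\Z[z]$ be nonzero. At most $s(G)X^{1-\tau/3+o(1)}$ elements of $\FF_0$ have, modulo some prime, a $\tau$-spread multiple root $r$ with $G(r)=0$.
\item[{\rm (b)}] At most $X^{1-\tau/9+o(1)}$ elements of $\FF_0$ have, modulo some prime $p\geq X^\tau$, either a $\tau$-spread root of multiplicity at least $3$, or two $\tau$-spread multiple roots $r_1,r_2$ with $r_1^\lambda\neq r_2^\lambda$.
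\end{itemize}
\end{theorem}

We treat three configurations together. Let $w(z,x)$ be one of
$${\rm I}\colon\ (x-z_1)^2,\qquad{\rm II}\colon\ (x-z_1)^3,\qquad{\rm III}\colon\ (x-z_1)^2(x-z_2)^2.$$
Let $\nu$ be the number of variables $z_i$, and let $\ell=\deg_xw$. Call $z\in\overline{\F}_p^{\,\nu}$ \emph{good} if its coordinates are $\tau$-spread, if $p\geq X^\tau$ in types II and III, and if $z_1^\lambda\neq z_2^\lambda$ in type III.

For $h\in\Z[x]$, let $J(h)\in\Z[z]^\ell$ be the coefficient vector of the remainder of $h$ on division by $w$. The map $J$ is additive. If $h\in\PP_{n+1}(2H)$, the entries of $J(h)$ have degree at most $n$ and $\ell^1$-norm at most $e^{O(n)}H$. For $u\in\PP$, we write $J_u=J(u(x^\lambda))$.

\subsection{A zero estimate}

The use of stabilizers in the next proof is modelled on zero estimates for group varieties \cite{MW}.

\begin{lemma}\label{lem:zero}
Let $z\in\overline{\F}_p^{\,\nu}$ be good, and let $Q\in\overline{\F}_p[y_1,\ldots,y_\ell]$ be nonzero of degree at most $d$. The proportion of $u\in\PP$ with $Q(J_u(z))=0$ is at most $dX^{-\tau/2^{\ell-1}+o(1)}$.
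\end{lemma}

\begin{proof}
Identify affine $\ell$-space with the algebra $R=\overline{\F}_p[x]/(w(z,x))$, and let $\xi=x^\lambda\in R$, so that $J_u(z)=u(\xi)$. Since $z$ is good, $\xi$ is a unit that generates $R$ over $\overline{\F}_p$.

The ring $\F_p[\xi]$ contains a field of scalars $\F$ with $\#\F\geq X^\tau$. In types II and III we take $\F=\F_p$. In type I we take $\F=\F_p(z_1^\lambda)$, noting that $\xi^{\#\F}=z_1^\lambda$.

For $W\subseteq R$, let $\mu(W)$ be the largest proportion of $u\in\PP$ for which $u(\xi)$ lies in a single translate of $W$. It suffices to prove that every irreducible subvariety $W$ of dimension $k<\ell$ and degree $\delta$ satisfies
\begin{equation}\label{eq:zero}
\mu(W)\leq\delta X^{-\tau/2^k+o(1)}.
\end{equation}
By Lemma \ref{lem:fibre}, each maximal ideal of $R$ has $\mu\leq2^mX^{-\tau}$. This proves \eqref{eq:zero} for points and for proper ideals.

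Now let $k\geq1$ and put $\mu=\mu(W)$. By induction and B\'ezout's inequality, any two distinct irreducible varieties $W',W''$ of dimension $k$ and degree $\delta$ satisfy
$$\mu(W'\cap W'')\leq\phi:=\delta^2X^{-\tau/2^{k-1}+o(1)}.$$
Let $U$ be the group of translations that preserve $W$.

Suppose first that $W$ is not a coset of $U$. Choose $y,y'\in W$ with $y-y'\notin U$. Then $U\subseteq(W-y)\cap(W-y')$, and so $\mu(U)\leq\phi$. After translating $W$, the set $A=\{u\in\PP\colon u(\xi)\in W\}$ has $\mu\,\#\PP$ elements. By Cauchy--Schwarz, the equation $u_1-u_2=u_3-u_4$ has at least $2^{-m}\mu^4(\#\PP)^3$ solutions in $A$. Put $\gamma=u_1(\xi)-u_2(\xi)$, so that $u_3(\xi)\in W\cap(W+\gamma)$. There are at most $\mu^2\phi(\#\PP)^3$ solutions with $\gamma\notin U$, and at most $\mu^2\mu(U)(\#\PP)^3$ with $\gamma\in U$. Hence $\mu^2\leq2^{m+1}\phi$, which gives \eqref{eq:zero}.

We may therefore assume that $W=U$. By Lemma \ref{lem:fibre}, the image of $\PP$ in $R/U$ has at most $2^m/\mu$ elements. The map $u\mapsto(u(\xi),\xi u(\xi))\in(R/U)^2$ thus takes at most $4^m/\mu^2$ values on $\PP_{m-1}(H)$. It follows that
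$$\mu(U\cap\xi^{-1}U)\geq\frac{\mu^2}{4^m(2H+1)}.$$
If $\xi U\neq U$, the left side is at most $\phi$, and \eqref{eq:zero} follows.

If $\xi U=U$, then $U$ is stable under $\F_p[\xi]$, and hence under $\F$. We may assume $\delta<\#\F$, since otherwise \eqref{eq:zero} is trivial. The line spanned by any nonzero element of $U$ then meets $U$ in more than $\delta$ points, and so lies in $U$. Thus $U$ is a proper ideal of $R$, a case already treated.
\end{proof}

\subsection{The auxiliary polynomial}

A \emph{marked set} is a subset $\B\subseteq\FF_0$, together with a prime $p_b$ and a good point $z_b\in\overline{\F}_{p_b}^{\,\nu}$ for each $b\in\B$, such that $J(b)(z_b)=0$. For $g\in\Z[z]$, put $Z(g)=\{b\in\B\colon g(z_b)=0\}$.

\begin{proposition}\label{prop:aux}
Let $\beta=\tau/3$ in type {\rm I} and $\beta=\tau/9$ in types {\rm II} and {\rm III}. There is a number $S=X^{\beta+o(1)}$ with the following property. Let $\B$ be a marked set, and let $\mathcal N$ be the number of distinct sets $Z(g)$ with $s(g)\leq S$. Then at least one of the following holds:
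\begin{itemize}
\item[{\rm (i)}] $\#\B\leq X^{1-\ell\beta+o(1)}\log(2\mathcal N)$;
\item[{\rm (ii)}] there is a family of nonzero elements of $\Z[z]$ of size at most $S$, with no common factor, such that $z_b$ is a common zero for at least half of the $b\in\B$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $d=\lceil X^\beta\rceil$, $K=\lfloor d^\ell/200\rfloor$ and $S=C_0dn\log(2H)$, where $C_0$ is a large absolute constant. Let $h_i=f_0+v_i(x^\lambda)$ for $1\leq i\leq K$, where the $v_i$ are independent and uniform in $\PP_m(2H)$.

Consider $u\in\PP$ and a set $E=\B\setminus Z(g)$ with $s(g)\leq S$ and $\#E\geq\#\B/4$. The probability that no $h_i-u(x^\lambda)$ lies in $E$ is at most
$$\exp\Big(-\frac{K\,\#\B}{4(4H+1)^m}\Big).$$
There are at most $\mathcal N\,\#\PP$ pairs $(u,E)$. Unless (i) holds, we can therefore fix the $h_i$ so that, for every such pair, some $h_i-u(x^\lambda)$ lies in $E$.

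Next we find a nonzero integer polynomial $Q(z,y)=\sum_{|\alpha|\leq d}c_\alpha(z)y^\alpha$ such that
\begin{equation}\label{eq:siegel}
Q(z,J(h_i))=0\quad\mbox{in }\Z[z]\qquad(1\leq i\leq K).
\end{equation}
Allow each $c_\alpha$ degree at most $nd$ in each variable. There are at least $(d^\ell/24)(nd+1)^\nu$ unknowns and at most $K(2nd+1)^\nu$ linear equations, so at least twice as many unknowns as equations. The coefficients of the equations are at most $(e^{O(n)}H)^d$. Siegel's lemma gives a solution in which the nonzero $c_\alpha$ have size $O(dn\log(2H))$. Divide the $c_\alpha$ by their greatest common divisor. This preserves \eqref{eq:siegel} and does not increase sizes.

For $u\in\PP$, put $g_u=Q(z,J_u)$. If $C_0$ is large, each $c_\alpha$ and each $g_u$ is either zero or of size at most $S$. Whenever $b=h_i-u(x^\lambda)$ lies in $\B$, we have $J_u(z_b)=J(h_i)(z_b)$, and so $g_u(z_b)=0$ by \eqref{eq:siegel}. By our choice of the $h_i$, the set $Z(g_u)$ must then contain at least three quarters of $\B$.

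This holds for every $u$. Hence, for at least half of the $b\in\B$, we have $Q(z_b,J_u(z_b))=0$ for at least half of the $u\in\PP$. Since $\beta<\tau/2^{\ell-1}$, Lemma \ref{lem:zero} forces $Q(z_b,y)$ to be the zero polynomial for these $b$. The nonzero $c_\alpha$ therefore satisfy (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}

For (a), additivity of the size allows us to assume that $G$ is irreducible. Mark the polynomials in question in type I by their roots $r$. Each $z_b$ determines a maximal ideal $\mathfrak m_b\subset\Z[z]$ containing $G$, and whether $b\in Z(g)$ depends only on $\mathfrak m_b$.

If $G\mid g$, then $Z(g)=\B$. Otherwise Lemma \ref{lem:bezout}(a) shows that $g$ lies in $O(s(G)S)$ of the ideals $\mathfrak m_b$. Hence $\log(2\mathcal N)\ll s(G)S\log\#\PP$, and alternative (i) gives $\#\B\leq s(G)X^{1-\beta+o(1)}$.

In alternative (ii), Lemma \ref{lem:bezout}(b) shows that $O(S^2)$ ideals account for half of $\B$. By Lemma \ref{lem:fibre}, at most $X^{1-\tau+o(1)}$ elements of $\FF_0$ vanish at a given $\tau$-spread element. Hence $\#\B\leq X^{1+2\beta-\tau+o(1)}$. As $\beta=\tau/3$, both alternatives give (a).

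For (b), mark the polynomials in type II or III, so that $\ell=\nu+2$. There are $\exp(O(S^{\nu+1}))$ polynomials of size at most $S$, and so alternative (i) gives $\#\B\leq X^{1-\beta+o(1)}$. In alternative (ii), there is a nonzero $G\in\Z[z_1]$ of size $O(S^2)$ vanishing at $z_b$ for half of the $b$. This is immediate in type II, and is Lemma \ref{lem:bezout}(c) in type III. Part (a) now gives $\#\B\leq X^{1+2\beta-\tau/3+o(1)}$. As $\beta=\tau/9$, both alternatives give (b). $\Box$

\section{Counting when the height is large}\label{sec:large}

In this section, $X=H^n$ and $\PP=\PP_n(H)$, and $o(1)$ tends to $0$ as $\min\{n,\log H/\log n\}\to\infty$. In particular,
$$(n\log H)^{O(n)}H^{O(1)}=X^{o(1)}.$$
Taking $C_1$ large makes every $o(1)$ as small as we wish. We apply Theorem \ref{thm:sieve} with $m=n$ and $\lambda=1$, so that $\FF$ is a single slice.

\subsection{Polynomials in an ideal}

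\begin{lemma}\label{lem:image}
Let $0\leq\sigma\leq1/5$. Let $\fa$ be an ideal of finite index $N\fa\geq X^\sigma$ that contains some $b\in\FF^\irr$. Then the image of $\PP$ in $\Z[x]/\fa$ has at least $X^{\sigma-2\sigma^2-o(1)}$ elements, and
$$\#(\fa\cap\FF)\leq X^{1-\sigma+2\sigma^2+o(1)}.$$
\end{lemma}

\begin{proof}
The second assertion follows from the first by Lemma \ref{lem:fibre}. Let the image have $X^\gamma$ elements; we may assume $\gamma\leq\sigma$. Put $n'=\lfloor n/2\rfloor$ and $\mathcal S=\fa\cap\PP_{n'}(2H)$. By the pigeonhole principle, $\#\mathcal S\geq X^{1/2-\gamma-o(1)}>1$. Let $g\in\Q[x]$ be the greatest common divisor of $\mathcal S$, and write $k=\kappa n$ for its degree.

Let $\Lambda_j$ be the lattice of elements of $\fa$ of degree less than $j$, with the Euclidean norm on coefficients. For $j\geq k$, let $\Lambda_j'\subseteq\Lambda_j$ consist of the multiples of $g$; it has rank $j-k$. Put $\rho=2\sqrt nH$, and let $\#_c\Lambda$ be the number of vectors of length at most $c\rho$ in a lattice $\Lambda$. For $c\in\{1,2\}$ and $\Lambda$ of rank $r\leq2n$, the usual volume arguments give
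$$\#_c\Lambda\geq X^{-o(1)}H^r/\det\Lambda.$$
They also give $\#_c\Lambda\leq X^{o(1)}H^r/\det\Lambda$ if $\Lambda$ has $r$ independent vectors of length at most $\rho$.

This upper bound applies to $\Lambda_n'$ and $\Lambda'_{n+k}$, by Lemma \ref{lem:span}. It also applies to $\Lambda_{n+k}$: since $b$ is irreducible, it is coprime to $g$, and so $b,xb,\ldots,x^{k-1}b$ are independent modulo $g$. Since $b$ is monic, $\det\Lambda_{n+k}=N\fa$.

The polynomials $u+x^{n'}v$ with $u,v\in\mathcal S$ show that $\#_1\Lambda_n'\geq X^{1-2\gamma-o(1)}$. Hence
$$1\leq\det\Lambda_n'\leq X^{2\gamma-\kappa+o(1)},$$
and in particular $\kappa\leq1/2$. The ratio $\det\Lambda'_{j+1}/\det\Lambda'_j$ is the distance from $\Lambda'_{j+1}\setminus\Lambda'_j$ to the real span of $\Lambda'_j$. It is non-increasing in $j$, because multiplication by $x$ is an isometry. As $\kappa(2\gamma-\kappa)\leq\gamma^2$, we obtain
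$$\frac{\det\Lambda'_{n+k}}{\det\Lambda'_n}\leq(\det\Lambda'_n)^{k/(n-k)}\leq X^{2\gamma^2+o(1)}.$$

Let $\Theta$ be the number of classes modulo $g$ represented by vectors of $\Lambda_n$ of length at most $\rho$. Then $\#_1\Lambda_n\leq\Theta\,\#_2\Lambda_n'$ and $\Theta\,\#_1\Lambda'_{n+k}\leq\#_2\Lambda_{n+k}$. Therefore
$$\#_1\Lambda_n\leq X^{o(1)}\,\frac{H^{n+k}}{N\fa}\cdot\frac{\det\Lambda'_{n+k}}{H^n}\cdot\frac{H^{n-k}}{\det\Lambda_n'}\leq X^{1-\sigma+2\gamma^2+o(1)}.$$
The pigeonhole principle gives $\#_1\Lambda_n\geq X^{1-\gamma}$. Hence $\gamma\geq\sigma-2\sigma^2-o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}(a)}

For each prime $p\geq7$, consider two kinds of ideals:
\begin{itemize}
\item $(p,w)$, where $w\in\F_p[x]$ is monic and squarefull of degree at least $3$;
\item $\bigcap_{j=1}^J(p^j,F_j)$, where $J\geq1$ and each $F_j$ is monic and nonconstant with $F_j'\equiv0\pmod{p^j}$.
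\end{itemize}
Call an ideal \emph{admissible} if it is a product of such ideals at distinct primes.

\begin{lemma}\label{lem:rankin}
There are $O(Y^{4/5})$ admissible ideals of index at most $Y$.
\end{lemma}

\begin{proof}
By Rankin's trick, it suffices to show that the sum of $(N\fa)^{-4/5}$ over the ideals of both kinds, at all primes, converges.

A squarefull polynomial is a square times a cube. There are thus at most $2p^{\lfloor j/2\rfloor}$ monic ones of degree $j$, and the first kind contributes $O(p^{-6/5})$ at $p$.

For the second kind, put $d_j=\deg F_j$ and $t=\sum d_j$. The polynomials $\sum p^{j-1}u_j$, where $\deg u_j<d_j$ and $u_j$ has coefficients in $[0,p)$, are distinct modulo the ideal. To see this, take the least $j$ at which two of them differ and reduce modulo $(p^j,F_j)$. So the index is at least $p^t$.

The congruence on $F_j'$ forces $p^j\mid d_j$, and hence $t\geq p$. It leaves $\prod_{i=1}^{d_j}\gcd(i,p^j)\leq p^{v_p(d_j!)}\leq p^{d_j/6}$ choices for $F_j$ modulo $p^j$. The contribution at $p$ is therefore at most $\sum_{t\geq p}(2p^{1/6-4/5})^t\ll0.6^p$.
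\end{proof}

Let $f\in\FF^\irr$ satisfy $D_f^\square>X^{1/1600}$. We distinguish two cases.

Suppose first that, for some $p\geq7$ dividing $D_f^\square$, the polynomial $w_p$ has a root $r$ with $\#\F_p(r)>X^{1/100}$. By Lemma \ref{lem:image}, applied to the kernel of evaluation at $r$, this root is $0.009$-spread. If $p\leq X^{1/400}$, we apply Theorem \ref{thm:sieve}(a) with $G$ the product of all primes up to $X^{1/400}$. Since $s(G)\ll X^{1/400}$, there are at most $X^{1-0.0005+o(1)}$ such $f$. If $p>X^{1/400}$, then every root of $f$ modulo $p$ is $0.0024$-spread, again by Lemma \ref{lem:image}. Since $\deg w_p\geq3$, Theorem \ref{thm:sieve}(b) leaves at most $X^{1-1/3750+o(1)}$ such $f$.

Suppose now that there is no such root. We claim that $f$ lies in an admissible ideal $\fa$ with
\begin{equation}\label{eq:range}
X^{1/3300}\leq N\fa\leq X^{1/20}.
\end{equation}
For each $p\geq7$ dividing $D_f^\square$, Lemma \ref{lem:local} provides an ideal $\fa_p\ni f$ with $N\fa_p\geq p^{v_p(D_f)/2}$, which is either $(p,w_p)$ or of the second kind. In the latter case it contains $(p^J,f)$, so that $N\fa_p\leq n^n$. By the same lemma, the primes $2,3,5$ contribute at most $(5n)^{3n}$ to $D_f^\square$. Hence $\prod N\fa_p\geq X^{1/3300}$.

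If every $N\fa_p$ is at most $X^{1/20}$, then either a single $\fa_p$ or a partial product satisfies \eqref{eq:range}. Otherwise $p^{\deg w_p}>X^{1/20}$ for some $p$. Remove irreducible factors from $w_p$, one or two copies at a time, keeping it squarefull. Each step divides the index by at most $X^{1/50}$, so we reach $w$ with $X^{3/100}<p^{\deg w}\leq X^{1/20}$. Since $p\leq X^{1/100}$, we have $\deg w\geq3$. This proves the claim.

Split \eqref{eq:range} into dyadic ranges. By Lemmas \ref{lem:image} and \ref{lem:rankin}, the range $N\fa\asymp X^\sigma$ accounts for at most $X^{1-\sigma/5+2\sigma^2+o(1)}$ irreducible polynomials. Since $\sigma/5-2\sigma^2>1/17000$ on $[1/3300,1/20]$, the proof is complete. $\Box$

\subsection{Proof of Theorem \ref{thm:tail}(b)}

We need two lemmas. The first is \cite[Theorem 1.6]{BST} with an explicit constant. The second is a crude relative form of the count in \cite{DK}.

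\begin{lemma}\label{lem:basis}
A number field $F$ has a $\Q$-basis of algebraic integers all of whose conjugates have absolute value at most $\rd(F)$.
\end{lemma}

\begin{proof}
Let $a=[F:\Q]$, and let $v_1,\ldots,v_a$ realize the successive minima $\mu_1\leq\cdots\leq\mu_a$ of $\mathcal O_F$ for the supremum norm. By Minkowski's second theorem, $\prod\mu_i\leq\rd(F)^{a/2}$. For each $i$, the products $v_jv_k$ with $j\leq i$ and $k\leq a+1-i$ span $F$. Otherwise, two subspaces of total dimension $a+1$ would be orthogonal for a nondegenerate form ${\rm Tr}(\alpha xy)$. Hence $\mu_a\leq\mu_i\mu_{a+1-i}$, and we multiply over $i$.
\end{proof}

\begin{lemma}\label{lem:DK}
Let $F$ be a number field of degree $a$, and let $k\geq1$ and $M\geq3$. The number of monic $g\in\mathcal O_F[x]$ of degree $k$ with $\prod_\sigma\Ma(\sigma g)\leq M$, where $\sigma$ runs over the complex embeddings of $F$, is at most $(2ak\log M)^{O(ak)}M^k$.
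\end{lemma}

\begin{proof}
List the $k$ roots of each $\sigma g$. Record which of these $ak$ roots are real, and how the others are paired by complex conjugation. For each root $\alpha$, record the least power $\rho_\alpha$ of $1+1/k$ that is at least $\max\{1,|\alpha|\}$. There are $(2ak\log M)^{O(ak)}$ possible records, and $\prod\rho_\alpha^k\leq3^{ak}M^k$.

Now cut the interval or disc of radius $\rho_\alpha$ into cells of diameter less than $k^{-2}\rho_\alpha^{1-k}$, and record the cell containing $\alpha$. There are $O(k^2\rho_\alpha^k)$ choices for a real root and $O(k^4\rho_\alpha^{2k})$ for a conjugate pair. The total number of records is as claimed.

Suppose two polynomials have the same record. For $j\leq k$, the difference of the $j$-th power sums of their roots is an element of $\mathcal O_F$ whose conjugates all have absolute value less than $1$. It is therefore zero, and the polynomials are equal by Newton's identities.
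\end{proof}

Let $K=K_f=\Q(\theta)$ with $f(\theta)=0$. Let $F\subseteq K$ have degree $a\geq2$ and $\rd(F)\leq H^{1/1600}$.

If $a<4000$, then Lemma \ref{lem:basis} gives an integral generator of $F$ with conjugates $O(H)$, so there are $H^{O(1)}$ possible fields $F$. The minimal polynomial of $\theta$ over $F$ determines $f$. By Lemma \ref{lem:DK}, there are at most $X^{1/2+o(1)}$ such $f$.

Suppose now that $a\geq4000$. Put $n_0=\lceil a/40\rceil n/a$, $A=2n_0$ and $B=80$, so that $A\leq0.0505n$ and $4n\leq AB\leq4.04n$. Let $V$ be the space of $Q\in\Q[x,y]$ with $\deg_xQ<A$ and $\deg_yQ<B$. We claim that there is $\xi\in\mathcal O_F$, with conjugates at most $Y=240n^2H^{1/1600}$, for which
\begin{equation}\label{eq:jets}
V\rightarrow K^3,\qquad Q\mapsto(Q,Q_x,Q_y)(\theta,\xi)
\end{equation}
is surjective.

The complexification of \eqref{eq:jets} takes values and first derivatives at the $n$ points $(\sigma\theta,\sigma\xi)$. Regard the $a$ conjugates of $\xi$ as independent variables. We can specialize them to $40$ distinct values, so that each of $40$ horizontal lines carries at most $n_0$ of the points. The first coordinates are distinct, so Hermite interpolation in $y$ and then in $x$ shows that the specialized map is surjective. Thus some maximal minor is a nonzero polynomial in the $a$ variables, of degree at most $240n$. It is nonzero at some combination of the basis of Lemma \ref{lem:basis} with integer coefficients in $[0,240n]$. This proves the claim.

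Put $T=H^{0.11}$. If $Q\in V$ has integer coefficients bounded by $T$, then
$$|\sigma Q(\theta,\xi)|\leq T_\sigma:=AB\,T\,Y^B\max\{1,|\sigma\theta|\}^A.$$
Distinct integers of $K$ differ by at least $1$ in some embedding. The number of possible values $Q(\theta,\xi)$ is therefore at most $O(1)^n\prod T_\sigma\leq T^nX^{0.1005+o(1)}$. By the pigeonhole principle, at least $T^{AB-2n}X^{0.0095-o(1)}$ integer polynomials in $V$ with coefficients bounded by $2T$ vanish at $(\theta,\xi)$. A subspace of dimension $r$ contains at most $(4T+1)^r$ of them, so they span a space of dimension greater than $AB-2n$.

The kernel of \eqref{eq:jets} has dimension $AB-3n$. The gradients of these polynomials at $(\theta,\xi)$ thus span a $\Q$-subspace of $K^2$ of dimension greater than $n$. Hence two of them, $Q_1$ and $Q_2$, have gradients that are independent over $K$, and $(\theta,\xi)$ is an isolated common zero of $Q_1$ and $Q_2$. Each pair $(Q_1,Q_2)$ has at most $(A+B)^2$ isolated zeros. The number of possible $f$ is therefore at most
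$$(A+B)^2(4T+1)^{2AB}\leq X^{0.8888+o(1)}.\eqno\Box$$

\subsection{Reducible polynomials}

\begin{proposition}\label{prop:redlarge}
If $C_1$ is large, $n\geq C_1$ and $H\geq n^{C_1}$, then the proportion of $f\in\FF$ that are reducible and have no root in $\{0,\pm1\}$ is $O(H^{-1}n^{-1/2})$.
\end{proposition}

\begin{proof}
An integer root $r$ has $|r|\leq H$. If $|r|\geq2$, the equation $f(r)=0$ determines $a_0,\ldots,a_{n-2}$ successively modulo $r$, and then determines $a_{n-1}$. Such roots account for a proportion at most
$$\frac1{2H+1}\sum_{|r|\geq2}\Big(\frac3{2|r|}\Big)^{n-1}\ll\frac{(3/4)^n}{H}.$$

Now put $M=2\sqrt nH$, and let $g$ be monic of degree $k$, with $2\leq k\leq n/2$ and $\Ma(g)\leq M$. Clearly $g$ has at most $(2H+1)^{n-k}$ multiples in $\FF$. Moreover, $\|gq\|_2\geq\Ma(g)$ for all monic $q\in\R[x]$, so the Gram--Schmidt lengths of $g,xg,x^2g,\ldots$ are at least $\Ma(g)$. Choosing the coefficients of $f/g$ from the top down, we find at most $(3M/\Ma(g))^{n-k}$ multiples in $\FF$. Combining the two bounds, there are at most
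$$(2H+1)^{n-2k}(3M/\Ma(g))^k.$$
Sum this over dyadic ranges of $\Ma(g)$, using Lemma \ref{lem:DK} with $F=\Q$. The proportion of $f$ with a factor of degree $k$ is at most $((n\log H)^{O(1)}/H)^k\leq H^{-3k/4}$. The sum over $k\geq2$ is $O(H^{-3/2})$, which suffices.
\end{proof}

\section{Counting when the height is small}\label{sec:small}

We now fix $C_1$ and assume $C_2\leq H\leq n^{C_1}$. Taking $C_2$ large makes both $H$ and $n$ as large as we wish, and $\log H=O(\log n)$. Probabilities refer to a uniformly random $f\in\FF$.

We use a weak form of Dobrowolski's theorem \cite{Dob}: a nonzero algebraic number $\alpha$ of degree at most $M$ that is not a root of unity has logarithmic Weil height
\begin{equation}\label{eq:dob}
h(\alpha)\gg M^{-2}.
\end{equation}
Recall also that a root of unity of degree at most $M$ has order at most $2M^2$.

\subsection{Equidistribution modulo an ideal}

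\begin{lemma}\label{lem:coprime}
Let $n^{1/5000}\leq M\leq n$, let $g_1,g_2\in\PP_M(2H)$ be nonzero, and let $\lambda,\lambda'$ be positive integers with $\lambda'\geq M^3\lambda$. Every common complex root of $g_1(x^{\lambda})$ and $g_2(x^{\lambda'})$ is zero or a root of unity.
\end{lemma}

\begin{proof}
Any other common root $\alpha$ would satisfy $h(\alpha^{\lambda'})\geq M^3h(\alpha^\lambda)\gg M$, by \eqref{eq:dob}. But $h(\alpha^{\lambda'})\leq\log\Ma(g_2)=O(\log n)$.
\end{proof}

Call $r\in\overline{\F}_p$ \emph{special} if it is zero or has multiplicative order at most $n^{1/10}$, and \emph{ordinary} otherwise. Put $L=n^{1/100}$. Call $r$ \emph{small} if $\#\F_p(r)\leq e^L$, and \emph{large} otherwise. We use the same words for the minimal polynomial $\pi$ of $r$ and for the maximal ideal $(p,\pi)$. The next argument is due to Konyagin \cite{Kon1} for prime moduli; see also \cite{BV}.

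\begin{lemma}\label{lem:equi}
Let $\fa$ be an ideal with $N\fa\leq\exp(5n^{1/50})$ that lies in no special maximal ideal. Then $\Prob(f\in\fa)\leq2/N\fa$.
\end{lemma}

\begin{proof}
Put $M=\lceil n^{1/40}\rceil$, so that $2^M>N\fa$. By the pigeonhole principle, there are nonzero $g_1,g_2\in\PP_M(1)$ with $g_1(x)\in\fa$ and $g_2(x^{M^3})\in\fa$. Let $\phi$ be the monic greatest common divisor of these two elements of $\fa$. By Lemma \ref{lem:coprime}, it is a product of a power of $x$ and cyclotomic polynomials of order at most $2M^2\leq n^{1/10}$. Thus $x$ and $\phi$ are units modulo $\fa$.

Let $\chi\colon\Z[x]/\fa\to\R/\Z$ be a nonzero homomorphism. We claim that any $2M^4$ consecutive exponents include an $i$ with $\|\chi(x^i)\|\geq1/M$. Suppose this fails for the block starting at $i_0$. Define a linear form $T$ on polynomials of degree less than $2M^4$ by letting $T(x^i)$ be the lift of $\chi(x^{i_0+i})$ to $(-1/M,1/M)$. On each shift of $g_1(x)$ or $g_2(x^{M^3})$, the value of $T$ is an integer of absolute value less than $1$, and so is zero. By Lemma \ref{lem:span}, $T$ vanishes on the multiples of $\phi$. Hence $\chi(x^{i_0}\phi v)=0$ for all $v\in\Z[x]$ of degree less than $M$. These $v$ represent all classes modulo $\fa$, because $\pm g_1$ is monic. So $\chi=0$, a contradiction.

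The uniform distribution on $[-H,H]\cap\Z$ has Fourier transform at most $1-c\|t\|^2$ in absolute value at $t$, for an absolute $c>0$. By the claim,
$$|\E\,e^{2\pi i\chi(f)}|\leq(1-cM^{-2})^{\lfloor n/(2M^4)\rfloor}\leq1/N\fa.$$
The lemma follows by Fourier inversion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}(c)}

Write $w_p=w_p^{\rm sp}w_p^{\rm o}$ according to special and ordinary roots. We exclude three events.

\vspace{5pt}
\noindent\emph{Event 1: modulo some prime, $f$ has a root $r$ of multiplicity at least $n^{1/5}$ with $\#\F_p(r)\leq\exp(n^{1/9})$.}

There are at most $\exp(2n^{1/9})$ possible maximal ideals. For each of them, the event determines at least $n^{1/5}$ of the lowest coefficients modulo $p$ in terms of the others. So the probability is at most $\exp(2n^{1/9})(2/3)^{n^{1/5}}$.

\vspace{5pt}
\noindent\emph{Event 2: for some $p$, the polynomial $w_p^{\rm o}$ has degree at least $3$ and has a large root.}

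For $p\leq2H$, the probability that $f\bmod p$ has a repeated irreducible factor of degree $d$ is at most $p^d(1/p+1/(2H))^{2d}\leq(3/4)^d$. A large root has $d>L/\log(2H)$, so these primes contribute $O(\exp(-n^{1/200}))$.

For $p>2H$, we use Theorem \ref{thm:sieve} with $m=\lfloor n^{1/4000}\rfloor$ and $X=H^m$. Choose primes $\lambda_i\in[2m^{4i-4},4m^{4i-4}]$ for $1\leq i\leq5$. We claim that if $r$ is large and ordinary, then $u\mapsto u(r^{\lambda_i})$ is injective on $\PP_m(H)$ for all but at most one $i$.

Otherwise $g_1(r^{\lambda_i})=g_2(r^{\lambda_j})=0$, where $i<j$ and $g_1,g_2\in\PP_m(2H)$ are nonzero. Since $p>2H$, the element $r$ is a root of nonconstant irreducible factors $A_1$ of $g_1(x^{\lambda_i})$ and $A_2$ of $g_2(x^{\lambda_j})$. These have degree at most $4m^{17}$ and size $O(m^{17})$. If $A_1=\pm A_2$, then Lemma \ref{lem:coprime} shows that $r$ is zero or has order at most $32m^{34}$, so that $r$ is special. If $A_1\neq\pm A_2$, then Lemma \ref{lem:bezout}(a) gives $\log\#\F_p(r)\ll m^{34}$, so that $r$ is small. This proves the claim.

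If $2H<p\leq X^{1/4}$, the large root is thus $1$-spread for some $\lambda_i\neq p$. We apply Theorem \ref{thm:sieve}(a) to every slice, with $G$ the product of the primes up to $X^{1/4}$. This gives probability at most $X^{-1/12+o(1)}$.

Now let $p>X^{1/4}$. Then $w_p^{\rm o}$ has either a large root of multiplicity at least $3$ or two distinct large roots $r_1,r_2$. Indeed, if the given large root is not in $\F_p$, we may use a conjugate; if it is in $\F_p$, then all roots are large. Of the five primes $\lambda_i$, at most two fail injectivity for one of these roots, at most one equals $p$, and at most one satisfies $(r_1/r_2)^{\lambda_i}=1$. So Theorem \ref{thm:sieve}(b) applies with $\tau=1/4$ for some $\lambda_i$. It gives probability at most $X^{-1/36+o(1)}$.

\vspace{5pt}
A \emph{cluster} is an ideal $(p,w)$, where all roots of $w$ are small and ordinary, and $w$ is one of the following: $\pi^2$ with $\pi$ irreducible of degree at least $2$; $\pi^3$ with $\pi$ linear; or $\pi_1^2\pi_2^2$ with $\pi_1\neq\pi_2$ linear. Put $j=\lceil L\rceil$.

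\vspace{5pt}
\noindent\emph{Event 3: $f$ lies in $j$ pairwise comaximal clusters.}

Each cluster has index at most $e^{4L}$, and the reciprocals of the indices have sum $O(\sum_pp^{-2})=O(1)$. Lemma \ref{lem:equi} applies to a product of $j$ comaximal clusters. So the probability is at most $O(1)^j/j!$.

\vspace{5pt}
If $C_2$ is large, the three events have total probability at most $\exp(-n^{1/5000})$. Let $f\in\FF^\irr$ avoid all of them.

A special maximal ideal containing $f$ contains either $x$ or a cyclotomic polynomial $\Phi_d$ with $d\leq n^{1/10}$. We have $1\leq|f(0)|\leq H$ and $1\leq|{\rm Res}(f,\Phi_d)|\leq((n+1)H)^d$. So each of these maximal ideals has index at most $\exp(n^{1/9})$, and the product of their indices is at most $\exp(n^{1/4})$. Since Event 1 fails,
$$\sum_p\deg w_p^{\rm sp}\log p\leq n^{1/5+1/4}.$$

Consider next the primes with $\deg w_p^{\rm o}\geq3$. For these, all roots of $w_p^{\rm o}$ are small. Choose a maximal family of pairwise comaximal clusters containing $f$; it has fewer than $j$ members. By maximality, each of these primes lies under a member of the family, and the family involves all but at most one irreducible factor of $w_p^{\rm o}$. These $w_p^{\rm o}$ therefore have at most $3j$ distinct irreducible factors altogether, and they contribute at most $3jLn^{1/5}$ to $\sum\deg w_p^{\rm o}\log p$.

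If $\deg w_p\geq3$ and $\deg w_p^{\rm o}\leq2$, then $\deg w_p\leq2\deg w_p^{\rm sp}$. We conclude that
$$\sum_{p\colon\deg w_p\geq3}\deg w_p\log p\leq2n^{9/20}+3jLn^{1/5}\leq n^{1/2}.$$
By Lemma \ref{lem:local}, $\log D_f^\square\leq(1+\log_2n)(n^{1/2}+2)\leq n^{2/3}$, where the term $2$ allows for the prime $2$. $\Box$

\subsection{Reducible polynomials}

\begin{proposition}\label{prop:redsmall}
If $C_2$ is large and $C_2\leq H\leq n^{C_1}$, then the proportion of $f\in\FF$ that are reducible, have $f(0)\neq0$ and have no cyclotomic factor is $O(n^{-2C_1})$.
\end{proposition}

Call a probability measure $\mu$ on $\F_p$ \emph{flat} if $\sum_{h\neq0}|\widehat\mu(h)|\leq1/10$, where $\widehat\mu(h)=\sum_x\mu(x)e^{2\pi ihx/p}$.

\begin{lemma}\label{lem:decouple}
Let $p_1,\ldots,p_r$ be distinct odd primes, and let $H$ be sufficiently large in terms of them. If $a$ is uniform on $[-H,H]\cap\Z$, then the law of $(a\bmod p_i)_i$ is a mixture of products of flat measures.
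\end{lemma}

\begin{proof}
With respect to the uniform measure, this law has density
$$1+\sum_{h\neq0}c_h\cos\Big(2\pi\sum_i\frac{h_ix_i}{p_i}+\varphi_h\Big),$$
where $c_h\geq0$ and $c_h\to0$ as $H\to\infty$. Fix $h\neq0$ and let $I=\{i\colon h_i\neq0\}$. For any phases $\psi_i$, the density
$$\prod_{i\in I}\Big(1+\frac1{10}\cos(2\pi h_ix_i/p_i+\psi_i)\Big)$$
defines a product of flat measures. Average it over all phases with $\sum\psi_i=\varphi_h$ modulo $2\pi$. The result is $1+2\cdot20^{-\#I}\cos(2\pi\sum h_ix_i/p_i+\varphi_h)$. Once $\sum c_h\leq20^{-r}$, our density is a convex combination of these averages and the constant $1$.
\end{proof}

The next lemma is a one-prime version of estimates in \cite{BKK}. We include a proof by their method.

\begin{lemma}\label{lem:oneprime}
There is an absolute constant $\delta>0$ with the following property. Let $p$ be odd, and let $f\in\F_p[x]$ be monic of degree $n$, with independent coefficients having flat laws $\mu_0,\ldots,\mu_{n-1}$. For $n^{1/10}<k\leq n/2$, the probability that $f$ has a divisor of degree $k$ is $O(n^{-\delta})$.
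\end{lemma}

\begin{proof}
Write $|D|=p^{\deg D}$ for monic $D$. We first show that, for an absolute $c>0$,
\begin{equation}\label{eq:level}
\sum_{\deg D\leq0.6n,\ x\nmid D}\big|\Prob(D\mid f)-|D|^{-1}\big|\ll e^{-c\sqrt n}.
\end{equation}
By Fourier inversion modulo $D$, the left side is at most $n\sum_{1\leq l\leq0.6n}p^{-l}\Sigma_l$. Here $\Sigma_l$ is the sum of $\prod_{i<n}|\widehat\mu_i(h_i)|$ over all reduced proper fractions $\sum_{i\geq0}h_ix^{-i-1}$ whose denominator has degree $l$ and is prime to $x$. Such a fraction is determined by its first $2l$ digits, and it never has $l$ consecutive zero digits. Hence
$$\Sigma_l\leq1.1^{2l}\,10^{2-\lfloor n/l\rfloor}\quad(2l\leq n),\qquad\Sigma_l\leq p^{2l-n}1.1^n\quad(2l>n).$$
Since $p\geq3$, this proves \eqref{eq:level}.

Let $\mathcal Q$ be the set of monic irreducibles $\pi\neq x$ of degree at most $y=n^{1/20}$, and let $\omega(g)$ be the number of them dividing $g$. Put $T=\sum_{\pi\in\mathcal Q}|\pi|^{-1}=\log y+O(1)$. For $j=\lfloor T/10\rfloor$, the bound \eqref{eq:level} gives $\E\binom{\omega(f)}j\leq T^j/j!+O(e^{-c\sqrt n})$. Therefore
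$$\Prob(\omega(f)>1.2T)\ll1.1^{-T/10}.$$
Also $\Prob(x^v\mid f)\leq(1.1/3)^v\leq e^{-v}$. Apart from an event of probability $1/n$, a divisor of degree $k$ thus yields a divisor prime to $x$ of some degree $k'\in[k-\log n,k]$. Since $2^{1.2}<e$, it is enough to prove, for each such $k'$, that
\begin{equation}\label{eq:weighted}
\sum_{\deg D=k',\ x\nmid D}\E\big(1_{D\mid f}\,2^{-\omega(f)}\big)\ll e^{-T}.
\end{equation}

Put $J=2\lceil5T\rceil$. For numbers $c_i\in[0,1]$ with elementary symmetric functions $e_j$, Bonferroni's inequalities state that
$$\prod(1-c_i)\leq\sum_{j\leq J}(-1)^je_j\leq\prod(1-c_i)+e_{J+1}.$$
If $\sum c_i\leq T$, then $e_{J+1}\leq T^{J+1}/(J+1)!\leq e^{-T}$.

For $D\mid f$, write $2^{-\omega(f)}=2^{-\omega(D)}\prod_{\pi\in\mathcal Q,\,\pi\nmid D}(1-\frac121_{\pi\mid f})$. Apply the first inequality to this product, then \eqref{eq:level}, then the second inequality. The moduli that occur have degree at most $k'+Jy\leq0.6n$, and each occurs at most $(n+1)^J=e^{O(\log^2n)}$ times. So the left side of \eqref{eq:weighted} is at most
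$$\prod_{\pi\in\mathcal Q}\Big(1-\frac1{2|\pi|}\Big)\cdot p^{-k'}\sum_{\deg D=k'}\ \prod_{\pi\in\mathcal Q}(1-c_\pi1_{\pi\mid D})+O(e^{-T}),$$
where $c_\pi=1-(2-|\pi|^{-1})^{-1}=\frac12-O(|\pi|^{-1})$. The first product is at most $e^{-T/2}$. Since $Jy\leq k'$, the same inequalities bound the average over $D$ by $\prod(1-c_\pi/|\pi|)+e^{-T}\ll e^{-T/2}$. This proves \eqref{eq:weighted}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:redsmall}:}
Such an $f$ has a monic irreducible factor $g\neq x$, not cyclotomic, of degree $k\leq n/2$.

For $k\leq n^{1/10}$, we argue as in \cite{Kon2}. The coefficients of $g$ are at most $2^k\Ma(f)$, so there are $\exp(O(n^{1/5}))$ possible $g$. Put $\lambda=\lceil n^{1/4}\rceil$. By \eqref{eq:dob}, each $g$ has a root $\alpha$ with $|\alpha|^\lambda\geq2H+1$. The equation $f(\alpha)=0$ then determines $a_0,a_\lambda,a_{2\lambda},\ldots$ in terms of the other coefficients. These factors thus contribute at most $\exp(O(n^{1/5}))\,3^{-n/\lambda}$.

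For larger $k$, fix $r$ odd primes with $r\delta\geq2C_1+1$, and take $C_2$ large enough for Lemma \ref{lem:decouple}. Condition, for each coefficient, on the component of the mixture from which it is drawn. The $r$ reductions of $f$ become independent, and each satisfies the hypothesis of Lemma \ref{lem:oneprime}. A factor of degree $k$ therefore has probability $O(n^{-r\delta})$, and we sum over $k$. $\Box$

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:irr}}\label{sec:proof}

Choose $C_1\geq40000$ large enough for Section \ref{sec:large}, and then choose $C_2$ large enough for Section \ref{sec:small}.

We begin with Theorem \ref{thm:irr}. Let $f\in\FF^\irr$ have Galois group other than $S_n$, and let $F$ be as in \eqref{eq:reduction}. If $n\geq C_1$ and $H\geq n^{C_1}$, then $f$ is counted by part (a) or part (b) of Theorem \ref{thm:tail}. Hence
$$P_n^\irr(H)\leq H^{-n/18000}+H^{-n/10}\leq H^{-n/20000}.$$
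If $C_2\leq H\leq n^{C_1}$, we use Minkowski's bound $\rd(F)>3/2$. It gives $D_f^\square\geq(3/2)^n>\exp(n^{2/3})$, so $f$ is counted by Theorem \ref{thm:tail}(c). This proves Theorem \ref{thm:irr}.

\vspace{5pt}
We turn to Theorem \ref{thm:main}, with $H_0=C_2$. For $H<H_0$, the bound $P_n(H)=O(1/H)$ is trivial. For the finitely many degrees $3\leq n<C_1$, both assertions follow from Bhargava's theorem $P_n(H)=O_n(1/H)$ \cite[Theorem 1]{Bh}. Assume then that $n\geq C_1$ and $H\geq C_2$.

The polynomials with $f(0)=0$ form a proportion $1/(2H+1)$ of $\FF$. We next bound the proportion with a cyclotomic factor. A sum of $j$ independent uniform variables on $[-H,H]\cap\Z$ takes any given value with probability at most $1/(2H+1)$, and also with probability $O(H^{-1}j^{-1/2})$, by the standard estimate for powers of the Dirichlet kernel.

For $d\leq n$, the $d$ coefficients of $f$ modulo $x^d-1$ are independent, and each involves at least $\lfloor n/d\rfloor$ of the $a_i$. The condition $\Phi_d\mid f$ determines $\varphi(d)$ of them in terms of the rest. Hence
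$$\Prob(\Phi_d\mid f)\ll\frac1H\sqrt{\frac dn}\ 3^{-\varphi(d)}.$$
For $d>n$, the same bound follows from $\Prob(\Phi_d\mid f)\leq(2H+1)^{-\varphi(d)}$. The sum over $d$ is $O(H^{-1}n^{-1/2})$.

The remaining reducible polynomials are covered by Proposition \ref{prop:redlarge} or Proposition \ref{prop:redsmall}, and the irreducible ones by Theorem \ref{thm:irr}. In both ranges of $H$ they contribute $O(H^{-1}n^{-1/2})$. Therefore
$$P_n(H)=\frac1{2H+1}+O\Big(\frac1{H\sqrt n}\Big),$$
as Theorem \ref{thm:main} asserts. $\Box$

\begin{thebibliography}{99}

\bibitem{A8} T. C. Anderson, S. Chow, R. Dietmann, D. Hokken, P. Koymans, R. J. Lemke Oliver, W. Sawin and M. Shusterman, The strong form of Van der Waerden's conjecture via twisted Chowla, arXiv:2608.22297.

\bibitem{BG} L. Bary-Soroker and N. Goldgraber, Full Galois groups of polynomials with slowly growing coefficients, arXiv:2404.13559.

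\bibitem{BKK} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, Irreducibility of random polynomials: general measures, {\it Invent. Math.} {\bf 233} (2023).

\bibitem{BK} L. Bary-Soroker and G. Kozma, Irreducible polynomials of bounded height, {\it Duke Math. J.} {\bf 169} (2020).

\bibitem{BP} O. Ben-Porath, Enumerative Galois theory via uniform Bombieri--Lang, arXiv:2612.46628.

\bibitem{Bh} M. Bhargava, Galois groups of random integer polynomials and van der Waerden's Conjecture, {\it Ann. of Math.} {\bf 201} (2025).

\bibitem{BST} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves, {\it J. Amer. Math. Soc.} {\bf 33} (2020).

\bibitem{BBK} G. Blachar, E. Breuillard and G. Kozma, Galois groups of random polynomials of large degree, arXiv:2609.40123.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, Irreducibility of random polynomials of large degree, {\it Acta Math.} {\bf 223} (2019).

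\bibitem{CD} S. Chow and R. Dietmann, Enumerative Galois theory for cubics and quartics, {\it Adv. Math.} {\bf 372} (2020).

\bibitem{Cou} J.-M. Couveignes, Enumerating number fields, {\it Ann. of Math.} {\bf 192} (2020).

\bibitem{Dob} E. Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, {\it Acta Arith.} {\bf 34} (1979).

\bibitem{DK} A. Dubickas and S. V. Konyagin, On the number of polynomials of bounded measure, {\it Acta Arith.} {\bf 86} (1998).

\bibitem{Ek} T. Ekedahl, An infinite version of the Chinese remainder theorem, {\it Comment. Math. Univ. St. Paul.} {\bf 40} (1991).

\bibitem{Gal} P. X. Gallagher, The large sieve and probabilistic Galois theory, {\it Proc. Sympos. Pure Math.} {\bf 24}, Amer. Math. Soc., 1973.

\bibitem{GK} L. Guth and N. H. Katz, Algebraic methods in discrete analogs of the Kakeya problem, {\it Adv. Math.} {\bf 225} (2010).

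\bibitem{Kon1} S. V. Konyagin, Estimates for Gaussian sums and Waring's problem modulo a prime, {\it Trudy Mat. Inst. Steklov.} {\bf 198} (1992).

\bibitem{Kon2} S. V. Konyagin, On the number of irreducible polynomials with $0,1$ coefficients, {\it Acta Arith.} {\bf 88} (1999).

\bibitem{MW} D. W. Masser and G. W\"ustholz, Zero estimates on group varieties I, {\it Invent. Math.} {\bf 64} (1981).

\bibitem{Se} J.-P. Serre, {\it Local Fields}, Graduate Texts in Mathematics {\bf 67}, Springer, 1979.

\bibitem{vdW} B. L. van der Waerden, Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt, {\it Monatsh. Math. Phys.} {\bf 43} (1936).

\end{thebibliography}

\end{document}
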